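\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{repthm}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1}.}\itshape}{\par\medskip}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\dom}{dom}
\newcommand{\U}{\mathbb U}
\newcommand{\B}{\mathbb B}
\begin{document}
\title{A note on the Menas property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A function \(f:\kappa\to\kappa\) has the \textit{Menas property} if for every \(\theta\geq\kappa\), there is a \(\kappa\)-complete fine ultrafilter \(U\) on \(P_\kappa(\theta)\) whose ultrapower \(j:V\to M\) satisfies \(|[\mathrm{id}]_U|^M<j(f)(\kappa)\). Menas \cite{Menas} used such functions to preserve strong compactness under forcing. He showed that every strongly compact limit of strongly compact cardinals carries one, and conjectured that this does not extend to all strongly compact cardinals. (See Hamkins's account in \cite{Hamkins}, where the property is named.) Every supercompact cardinal carries such a function, and Hamkins proved that one can be added to any strongly compact cardinal by forcing. As far as we know, no model without one has been found.

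Here we use ideas from Goldberg's study of cardinal preserving embeddings \cite{Goldberg} to prove Menas's conjecture:
\begin{repthm}{MenasThm}
Relative to a supercompact cardinal, it is consistent that \(\kappa\) is strongly compact and no function \(f:\kappa\to\kappa\) has the Menas property. Relative to two supercompact cardinals, one can also have a strongly compact cardinal below \(\kappa\).
\end{repthm}

Goldberg's argument rests on the tightness function \(t_j\), where \(t_j(\mu)\) is the least size in \(M\) of a set covering \(j[\mu]\). His key lemma limits the growth of \(t_j\) from \(\mu\) to \(\mu^+\) when \(\cf(\mu)<\crit(j)\). The Menas property limits its growth from \(\kappa\) onwards. We show that at any \(\mu\) of cofinality at least \(\kappa\), the opposite behavior can be imposed on all embeddings at once:
\begin{repthm}{JumpThm}
Suppose \(\kappa\) is supercompact, \(\mu\) is a cardinal with \(\cf(\mu)\geq\kappa\) and \(2^\mu=\mu^+\), and \(\tau<\kappa\) is regular. There is a forcing extension, preserving cofinalities greater than or equal to \(\kappa\), in which the following hold.
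\begin{enumerate}
\item \(\kappa\) is the least strongly compact cardinal above \(\tau\).
\item If \(j:V\to M\) is elementary, \(\crit(j)=\kappa\), and \(t_j(\mu)<j(\kappa)\), then \(j(f)(t_j(\mu))<t_j(\mu^+)\) for every \(f:\kappa\to\kappa\).
\item Every \(\nu\leq\tau\) that was indestructibly supercompact in the ground model is strongly compact.
\end{enumerate}
\end{repthm}

\section{The proofs}
We begin with the material we need from \cite{Goldberg}.
\begin{defn}
Let \(j:V\to M\) be an elementary embedding. For a cardinal \(\mu\), the \textit{tightness} \(t_j(\mu)\) is the minimum of \(|A|^M\) over all \(A\in M\) with \(j[\mu]\subseteq A\).
\end{defn}
One may replace \(\mu\) here with any set of size \(\mu\). The function \(t_j\) is nondecreasing and fixes \(\crit(j)\). Goldberg \cite[Theorem 2.3]{Goldberg} extracts the following from the work of Ketonen.
\begin{thm}[Ketonen, \cite{Ketonen}]\label{KetonenThm}
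For any elementary \(j:V\to M\) and any regular \(\lambda\), \(t_j(\lambda)=\cf^M(\sup j[\lambda])\).\qed
\end{thm}
The next proposition is a computation from the proof of \cite[Lemma 2.4]{Goldberg}. It shows that the cofinality hypothesis in Theorem \ref{JumpThm} is necessary: without it, (2) fails for the function \(f(\alpha)=2^{|\alpha|}\).
\begin{prp}[Goldberg]
If \(j:V\to M\) is elementary and \(\mu\) is a singular cardinal of cofinality \(\iota<\crit(j)\), then \(t_j(\mu^+)\leq(2^{t_j(\mu)})^M\).
\begin{proof}
Let \(A\in M\) cover \(j[\mu]\) with \(|A|^M=t_j(\mu)\). If \(s:\iota\to\mu\), then \(j(s)=j\circ s\) maps \(\iota\) into \(A\). So \(({}^\iota A)^M\) covers \(j[{}^\iota\mu]\). Since \(\mu^+\leq\mu^\iota\), we get \(t_j(\mu^+)\leq(t_j(\mu)^\iota)^M\leq(2^{t_j(\mu)})^M\).
\end{proof}
\end{prp}

To obtain lower bounds on tightness, we use Solovay's idea \cite{Solovay} of reading off \(j[\mu]\) from the stationary sets that reflect at \(\sup j[\mu^+]\). The reflecting sets give a cover of \(j[\mu]\), while by Theorem \ref{KetonenThm} the cofinality of the reflection point is \(t_j(\mu^+)\). We will therefore arrange that many sets can reflect together only at points of much larger cofinality.

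Until Theorem \ref{JumpThm}, fix an inaccessible \(\kappa\), a regular \(\tau<\kappa\), and a cardinal \(\mu\geq\kappa\) with \(\mu^{<\kappa}=\mu\) and \(2^\mu=\mu^+\). Let \(\lambda=\mu^+\), and let \(I\) be the disjoint union of \(\mu\) and \({}^\kappa\kappa\).
\begin{defn}
A \textit{labeling} is a partial function \(c\) from \(\{\beta<\lambda:\cf(\beta)=\tau\}\) to \(I\). For \(\delta<\lambda\) with \(\tau<\cf(\delta)<\kappa\), let
\[R_c(\delta)=\{i\in I: c^{-1}\{i\}\cap\delta\text{ is stationary in }\delta\}.\]
We say \(c\) is \textit{sparse at \(\delta\)} if
\[f(|R_c(\delta)\cap\mu|)<\cf(\delta)\quad\text{for all }f\in R_c(\delta)\cap{}^\kappa\kappa.\]
It is \textit{sparse} if it is sparse at every such \(\delta\). It is \textit{full} if \(c^{-1}\{i\}\) is stationary in \(\lambda\) for every \(i\in I\).
\end{defn}
The fibers of \(c\) are disjoint, so \(|R_c(\delta)|\leq\cf(\delta)<\kappa\) and the definition makes sense. Sparseness at \(\delta\) depends only on \(c\restriction\delta\). It is absolute to extensions with no new \(\mu\)-sequences of ordinals.
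\begin{lma}\label{KeyLma}
Suppose there is a full sparse labeling. If \(j:V\to M\) is elementary, \(\crit(j)>\tau\), and \(t_j(\lambda)<j(\kappa)\), then \(j(f)(t_j(\mu))<t_j(\lambda)\) for all \(f:\kappa\to\kappa\).
\begin{proof}
Let \(c\) be the labeling and let \(\delta=\sup j[\lambda]\). By Theorem \ref{KetonenThm}, \(\cf^M(\delta)=t_j(\lambda)\), which lies strictly between \(\tau\) and \(j(\kappa)\). In particular \(\delta<j(\lambda)\). Let \(R\) be \(R_{j(c)}(\delta)\) as computed in \(M\).

We claim \(j[I]\subseteq R\). Fix \(i\in I\) and a club \(C\subseteq\delta\) in \(M\). The set of \(\beta<\lambda\) with \(\sup j[\beta]\in C\) contains a club, so by fullness it contains some \(\beta\) with \(c(\beta)=i\). Since \(\cf(\beta)=\tau<\crit(j)\), we have \(j(\beta)=\sup j[\beta]\). Thus \(j(\beta)\in C\) and \(j(c)(j(\beta))=j(i)\), which proves the claim.

Now fix \(f\). Increasing it if necessary, assume it is nondecreasing. By the claim, \(j(f)\in R\) and \(R\cap j(\mu)\) covers \(j[\mu]\). Since \(j(c)\) is sparse at \(\delta\) in \(M\),
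\[j(f)(t_j(\mu))\leq j(f)(|R\cap j(\mu)|^M)<\cf^M(\delta)=t_j(\lambda).\qedhere\]
\end{proof}
\end{lma}

It remains to produce a full sparse labeling while keeping \(\kappa\) strongly compact. Such a labeling is incompatible with supercompactness. We will see, however, that \(\kappa\) becomes supercompact once all but fewer than \(\kappa\) of the fibers \(c^{-1}\{\alpha\}\), \(\alpha<\mu\), are made nonstationary. Our model is the intersection of these extensions.

Resurrecting a large cardinal in this way goes back to Kunen \cite{Kunen}. The closest precedent for our use of it is a construction of Gitik, developed by You and Yuan \cite{YouYuan}. There an ascent path makes the resurrecting generic available over a small ultrapower, which preserves partial strong compactness.

A poset is \textit{\(\tau\)-directed closed} if its directed subsets of size less than \(\tau\) have lower bounds. It is \textit{\(\theta\)-strategically closed} if the player who moves at even and limit stages in the usual game of descending conditions can keep the play going at all stages below \(\theta\).
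\begin{defn}
The conditions of \(\U\) are triples \(p=(\gamma_p,c_p,\langle C^p_\alpha:\alpha<\mu\rangle)\) such that:
\begin{itemize}
\item \(\gamma_p<\lambda\), and \(c_p\) is a sparse labeling with \(\dom(c_p)\subseteq\gamma_p+1\);
\item each \(C^p_\alpha\) is a closed, possibly empty, subset of \(\gamma_p+1\) disjoint from \(c_p^{-1}\{\alpha\}\).
\end{itemize}
We set \(q\leq p\) if \(\gamma_q\geq\gamma_p\), \(c_q\restriction(\gamma_p+1)=c_p\), and each \(C^q_\alpha\) end-extends \(C^p_\alpha\). For \(x\in P_\kappa(\mu)\), let \(\U_x\) consist of those \(p\) with \(C^p_\alpha=\emptyset\) for all \(\alpha\in x\). Thus \(\U=\U_\emptyset\).
\end{defn}
Call \(\gamma_p\) the \textit{height} of \(p\). A condition \(p\) is \textit{flat} in \(\U_x\) if \(\gamma_p\notin\dom(c_p)\) and \(\gamma_p\in C^p_\alpha\) for all \(\alpha\in\mu\setminus x\). Every condition has flat extensions of arbitrarily large height: append a large successor ordinal to each \(C^p_\alpha\) with \(\alpha\notin x\).

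Suppose \(Z\subseteq\U_x\) is a directed set of flat conditions whose heights have a supremum \(\delta<\lambda\) that is not attained. Let \(c_Z=\bigcup_{p\in Z}c_p\). Let \(C^Z_\alpha=\{\delta\}\cup\bigcup_{p\in Z}C^p_\alpha\) for \(\alpha\notin x\), and let \(C^Z_\alpha=\emptyset\) for \(\alpha\in x\). Then
\[p_Z=(\delta,c_Z,\langle C^Z_\alpha:\alpha<\mu\rangle)\]
is a flat lower bound of \(Z\), unless \(\tau<\cf(\delta)<\kappa\) and \(c_Z\) fails to be sparse at \(\delta\).
\begin{lma}\label{BasicLma}
Each \(\U_x\) has size \(\lambda\) and is \(\tau\)-directed closed and \(\lambda\)-strategically closed. If \(x\subseteq y\), then \(\U_y\) is a complete suborder of \(\U_x\).
\begin{proof}
The size is \(\lambda\) because \(2^\mu=\lambda\).

Given a directed set of fewer than \(\tau\) conditions, take the supremum of the heights, the union of the labelings, and for each \(\alpha\) the closure of the union of the sets \(C^p_\alpha\). Any new height or closure point has cofinality less than \(\tau\). So it carries no label and is subject to no sparseness requirement, and we have a lower bound.

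For strategic closure, the even player always plays flat conditions of strictly increasing height. At a limit stage she plays \(p_Z\), where \(Z\) is the set of her previous moves. Their heights form a club in \(\delta\) disjoint from \(\dom(c_Z)\). So no fiber of \(c_Z\) is stationary in \(\delta\), and \(p_Z\) is a condition.

Finally, for \(p\in\U_x\), let \(p^y\in\U_y\) be the result of replacing \(C^p_\alpha\) with \(\emptyset\) for all \(\alpha\in y\). This map preserves order and fixes \(\U_y\) pointwise, so conditions of \(\U_y\) that are compatible in \(\U_x\) are compatible in \(\U_y\). If \(r\in\U_y\) extends \(p^y\), then putting the sets \(C^p_\alpha\) for \(\alpha\in y\) back into \(r\) gives a common extension of \(p\) and \(r\) in \(\U_x\).
\end{proof}
\end{lma}
In particular, \(\U\) adds no \(\mu\)-sequences of ground model sets and preserves all cofinalities. Let \(G\subseteq\U\) be generic, let \(W_x=V[G\cap\U_x]\), and let \(c=\bigcup_{p\in G}c_p\). Then \(c\) is a sparse labeling that belongs to every \(W_x\).
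\begin{lma}\label{StatLma}
For each \(i\in I\), there is some \(x\in P_\kappa(\mu)\) such that \(c^{-1}\{i\}\) is stationary in \(W_x\).
\begin{proof}
Let \(x=\{i\}\cap\mu\). Fix \(p\in\U_x\) and a \(\U_x\)-name \(\dot E\) for a club in \(\lambda\). Build a descending sequence \(\langle p_\eta:\eta\leq\tau\rangle\) of flat conditions below \(p\), with heights \(\gamma_\eta\), such that \(p_{\eta+1}\) forces that \(\dot E\) meets the interval \((\gamma_\eta,\gamma_{\eta+1})\). At a limit \(\eta\), let \(p_\eta=p_Z\) for \(Z=\{p_\xi:\xi<\eta\}\). This is a condition because its height has cofinality at most \(\tau\).

The ordinal \(\gamma_\tau\) has cofinality \(\tau\). Modify \(p_\tau\) by giving \(\gamma_\tau\) the label \(i\). The result is a condition of \(\U_x\), since if \(i<\mu\), its \(i\)-th closed set is empty. It extends \(p_\eta\) for all \(\eta<\tau\), so it forces that \(\gamma_\tau\) is an element of \(\dot E\) with label \(i\).
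\end{proof}
\end{lma}

To make \(\kappa\) supercompact in each \(W_x\), we prepare the ground model by Laver's method \cite{Laver}. We use the standard facts about Easton support iterations and the lifting of embeddings from \cite{Cummings}.
\begin{lma}\label{PrepLma}
Suppose \(\kappa\) is supercompact in a model \(\bar V\) and \(\tau<\kappa\) is regular. There is a \(\tau\)-directed closed, \(\kappa\)-cc poset \(\mathbb P\) of size \(\kappa\) whose generic extensions \(V=\bar V[K]\) have the following property.

Let \(\mathbb Q\in V\) be \(\tau\)-directed closed and \(\kappa\)-strategically closed, let \(g\subseteq\mathbb Q\) be generic, and let \(\chi\) be a sufficiently large cardinal. Then in a generic extension \(V[g][H]\) adding no \(\chi\)-sequences to \(V[g]\), there is an elementary \(j:V\to M\) with \(\crit(j)=\kappa\) and \(j(\kappa)>\chi\), such that \(M\) is closed under \(\chi\)-sequences in \(V[g][H]\).
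\begin{proof}
Work in \(\bar V\) and fix a Laver function \(\ell\). Let \(\mathbb P\) be the Easton support iteration of length \(\kappa\) that is nontrivial at stage \(\alpha\) only in the following case: \(\alpha>\tau\) is inaccessible, \(\ell[\alpha]\subseteq\bar V_\alpha\), and \(\ell(\alpha)\) is a pair whose first coordinate is a \(\mathbb P_\alpha\)-name for a \(\tau\)-directed closed, \(\alpha\)-strategically closed poset. In that case we force with this poset.

Given \(\mathbb Q\), choose a name \(\dot{\mathbb Q}\) for it that is forced to have the two closure properties. For large \(\chi\), there is a \(\chi\)-supercompactness embedding \(j:\bar V\to\bar M\) with \(j(\ell)(\kappa)=(\dot{\mathbb Q},\chi)\). Then \(j(\mathbb P)\) factors as \(\mathbb P*\dot{\mathbb Q}*\dot{\mathbb T}\), where the tail \(\mathbb T\) has no nontrivial stage at or below \(\chi\). So \(\mathbb T\) is \(\chi^+\)-strategically closed in \(\bar M[K*g]\). This model is closed under \(\chi\)-sequences in \(V[g]\), so \(\mathbb T\) adds no \(\chi\)-sequences over \(V[g]\). Let \(H\subseteq\mathbb T\) be \(V[g]\)-generic. Then \(j\) lifts to an embedding of \(V\) into \(M=\bar M[K*g*H]\), and \(M\) is closed under \(\chi\)-sequences in \(V[g][H]\).
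\end{proof}
\end{lma}
From now on, \(V\) is such an extension. Taking \(\mathbb Q\) to be trivial and deriving ultrafilters from \(j\), we see that \(\kappa\) is supercompact in \(V\).
\begin{lma}\label{SuperLma}
For every \(x\in P_\kappa(\mu)\), \(\kappa\) is supercompact in \(W_x\).
\begin{proof}
Let \(g=G\cap\U_x\) and fix \(\theta\geq\lambda\). Apply Lemma \ref{PrepLma} to \(\U_x\), with \(\chi\) at least \(2^{\theta^{<\kappa}}\) as computed in \(V[g]\), to obtain \(H\) and \(j:V\to M\). Let
\[Z=\{j(p):p\in g\text{ is flat}\}.\]
By the closure of \(M\), both \(Z\) and \(j\restriction\lambda\) belong to \(M\). In \(M\), \(Z\) is a directed set of flat conditions of \(j(\U_x)\), and their heights have supremum \(\delta=\sup j[\lambda]\). Since \(\cf^M(\delta)=\lambda<j(\kappa)\), we have \(\delta<j(\lambda)\). To see that \(p_Z\) is a condition, we must check that \(c_Z\) is sparse at \(\delta\) in \(M\). Let \(R\) be \(R_{c_Z}(\delta)\) as computed in \(M\).

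For \(\alpha\in j(\mu)\setminus j(x)\), the set \(C^Z_\alpha\cap\delta\) is a club in \(\delta\) disjoint from \(c_Z^{-1}\{\alpha\}\). Hence \(R\cap j(\mu)\subseteq j(x)=j[x]\), and so \(\rho=|R\cap j(\mu)|^M\) is less than \(\kappa\).

Now suppose \(F\in R\cap j({}^\kappa\kappa)\). The limit points of \(j[\lambda]\) below \(\delta\) form a club in \(M\), so one of them, say \(\sup j[\beta]\) with \(\beta\) a limit ordinal, has label \(F\). It therefore has cofinality \(\tau\). Since \(V[g][H]\) has the same \(\tau\)-sequences of ordinals as \(V\), \(\cf^V(\beta)=\tau\), and so \(\sup j[\beta]=j(\beta)\). It follows that \(F=c_Z(j(\beta))=j(f)\), where \(f=c(\beta)\) is a function from \(\kappa\) to \(\kappa\) in \(V\). Therefore
\[F(\rho)=f(\rho)<\kappa<\cf^M(\delta),\]
as required.

Thus \(p_Z\) is a lower bound of \(j[g]\). Let \(g^*\subseteq j(\U_x)\) be \(V[g][H]\)-generic with \(p_Z\in g^*\), and lift \(j\) to \(j:V[g]\to M[g^*]\). The poset \(j(\U_x)\) is \(j(\lambda)\)-strategically closed in \(M\), so by the closure of \(M\), it adds no \(\chi\)-sequences to \(V[g][H]\). The normal fine \(V[g]\)-ultrafilter on \(P_\kappa(\theta)\) derived from \(j\) using \(j[\theta]\) is a subset of \(V[g]\) of size at most \(\chi\). Hence it belongs to \(V[g]=W_x\).
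\end{proof}
\end{lma}

We now pass to the intersection. Let \(\B\) be the Boolean completion of \(\U\), and view \(G\) as a generic ultrafilter on \(\B\). By Lemma \ref{BasicLma}, the completion \(\B_x\) of \(\U_x\) is a complete subalgebra of \(\B\), and \(\B_y\subseteq\B_x\) whenever \(x\subseteq y\). Set
\[\B_\infty=\bigcap_{x\in P_\kappa(\mu)}\B_x\qquad\text{and}\qquad N=V[G\cap\B_\infty].\]
Then \(N\) is a generic extension of \(V\) contained in every \(W_x\). Since \(|P_\kappa(\mu)|=\mu\), every function in \(V[G]\) from \(P_\kappa(\mu)\) into \(V\) belongs to \(V\). The next lemma adapts an argument of Jech \cite{Jech} for descending sequences of algebras.
\begin{lma}\label{IntersectionLma}
If a set of ordinals belongs to every \(W_x\), then it belongs to \(N\).
\begin{proof}
Let \(A\subseteq\theta\) be such a set. For each \(x\), choose \(a_x:\theta\to\B_x\) in \(V\) with \(A=\{\xi:a_x(\xi)\in G\}\). The sequence \(\langle a_x:x\in P_\kappa(\mu)\rangle\) belongs to \(V\). Let
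\[b_x=\bigwedge\{a_y(\xi)\leftrightarrow a_z(\xi):y,z\supseteq x,\ \xi<\theta\}.\]
Then \(b_x\in\B_x\), and \(b_x\in G\) by genericity. If \(x\subseteq y\), then \(b_x\wedge a_x(\xi)\leq b_y\wedge a_y(\xi)\). So the join
\[u(\xi)=\bigvee_{y}\,(b_y\wedge a_y(\xi))\]
does not change if we restrict to those \(y\) containing a given \(x\). This shows that \(u(\xi)\in\B_x\) for every \(x\), that is, \(u(\xi)\in\B_\infty\). Finally \(A=\{\xi:u(\xi)\in G\}\), so \(A\in N\).
\end{proof}
\end{lma}
Strong compactness passes to \(N\) by averaging ultrafilters, as in Menas's proof \cite{Menas} that a measurable limit of strongly compact cardinals is strongly compact.
\begin{lma}\label{CompactLma}
If \(\nu\leq\kappa\) is strongly compact in every \(W_x\), then \(\nu\) is strongly compact in \(N\).
\begin{proof}
In \(V\), fix a \(\kappa\)-complete fine ultrafilter \(D\) on \(P_\kappa(\mu)\). It remains one in \(V[G]\), since no \(\mu\)-sequences are added. Fix \(\theta\geq\nu\). The set \(Y=P_\nu(\theta)\) is the same in all the models under consideration. For each \(x\), choose a \(\B_x\)-name whose value \(U_x\) is a \(\nu\)-complete fine ultrafilter on \(Y\) in \(W_x\). The sequence of these names belongs to \(V\). Therefore \(\langle U_y:y\supseteq x\rangle\in W_x\) for every \(x\). Let
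\[U=\{A\in P(Y)\cap N:\{y:A\in U_y\}\in D\}.\]
Each \(U_y\) measures every set in \(P(Y)\cap N\), because \(N\subseteq W_y\). Hence \(U\) is a fine ultrafilter on \(P(Y)\cap N\), closed under intersections of sequences in \(N\) of length less than \(\nu\).

Since \(D\) is fine, the definition of \(U\) is unchanged if we restrict to those \(y\) containing a given \(x\). Thus \(U\in W_x\) for all \(x\). Using an enumeration of \(P(Y)\cap N\) in \(N\), code \(U\) by a set of ordinals. Then \(U\in N\) by Lemma \ref{IntersectionLma}.
\end{proof}
\end{lma}

Below, \(\nu\) is called \textit{indestructibly supercompact} if it is supercompact after any \(\nu\)-directed closed forcing.
\begin{thm}\label{JumpThm}
Suppose \(\kappa\) is supercompact, \(\mu\) is a cardinal with \(\cf(\mu)\geq\kappa\) and \(2^\mu=\mu^+\), and \(\tau<\kappa\) is regular. There is a forcing extension, preserving cofinalities greater than or equal to \(\kappa\), in which the following hold.
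\begin{enumerate}
\item \(\kappa\) is the least strongly compact cardinal above \(\tau\).
\item If \(j:V\to M\) is elementary, \(\crit(j)=\kappa\), and \(t_j(\mu)<j(\kappa)\), then \(j(f)(t_j(\mu))<t_j(\mu^+)\) for every \(f:\kappa\to\kappa\).
\item Every \(\nu\leq\tau\) that was indestructibly supercompact in the ground model is strongly compact.
\end{enumerate}
\begin{proof}
Call the ground model \(\bar V\), and let \(V\) be the extension given by Lemma \ref{PrepLma}. Since \(|\mathbb P|=\kappa\), we still have \(2^\mu=\mu^+\) in \(V\). Since \(\kappa\) is supercompact in \(V\) and \(\cf(\mu)\geq\kappa\), Solovay's theorem \cite{Solovay} gives \(\mu^{<\kappa}=\mu\). So we may form \(G\), \(c\), the models \(W_x\), and \(N\) as above. The model \(N\) is a forcing extension of \(\bar V\) that preserves cofinalities greater than or equal to \(\kappa\).

By Lemmas \ref{SuperLma} and \ref{CompactLma}, \(\kappa\) is strongly compact in \(N\). Each \(W_x\) is a \(\tau\)-directed closed extension of \(\bar V\), so Lemma \ref{CompactLma} also gives (3).

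The labeling \(c\) belongs to \(N\) by Lemma \ref{IntersectionLma}, and it is sparse there. The set \(I\) is the same in \(N\) as in \(V\). By Lemma \ref{StatLma}, each fiber of \(c\) is stationary in some \(W_x\), and hence in the smaller model \(N\). So \(c\) is full in \(N\).

Work in \(N\). Clause (2) is trivial if \(t_j(\mu^+)\geq j(\kappa)\), and otherwise it follows from Lemma \ref{KeyLma}. To finish (1), suppose \(\tau<\nu<\kappa\) and \(\nu\) is strongly compact. Take \(j\) with critical point \(\nu\) and \(t_j(\mu^+)<j(\nu)\). Applying Lemma \ref{KeyLma} to the constant function with value \(\nu\) gives \(j(\nu)<t_j(\mu^+)\), a contradiction.
\end{proof}
\end{thm}

\begin{thm}\label{MenasThm}
Relative to a supercompact cardinal, it is consistent that \(\kappa\) is strongly compact and no function \(f:\kappa\to\kappa\) has the Menas property. Relative to two supercompact cardinals, one can also have a strongly compact cardinal below \(\kappa\).
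\begin{proof}
Let \(\kappa\) be supercompact. By performing Laver's preparation and then adding a Cohen subset of \(\kappa^+\), we may assume \(2^\kappa=\kappa^+\). Pass to the model of Theorem \ref{JumpThm} with \(\mu=\kappa\) and \(\tau=\omega\). Suppose \(\theta\geq\kappa^+\) and \(j:V\to M\) is the ultrapower by a \(\kappa\)-complete fine ultrafilter \(U\) on \(P_\kappa(\theta)\). Then \(t_j(\kappa)=\kappa\), and \([\mathrm{id}]_U\) covers \(j[\kappa^+]\). So for every \(f:\kappa\to\kappa\),
\[j(f)(\kappa)<t_j(\kappa^+)\leq|[\mathrm{id}]_U|^M,\]
and \(f\) does not have the Menas property.

Given a second supercompact cardinal \(\nu<\kappa\), first make \(\nu\) indestructibly supercompact. Then arrange \(2^\kappa=\kappa^+\) as above, starting the preparation for \(\kappa\) above \(\nu\). This forcing is \(\nu\)-directed closed, so \(\nu\) remains indestructibly supercompact. Now apply Theorem \ref{JumpThm} with \(\mu=\kappa\) and \(\tau=\nu\).
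\end{proof}
\end{thm}

In these models the Menas property fails as early as possible, namely at \(\theta=\kappa^+\). The second part of Theorem \ref{MenasThm} shows that in Menas's positive result, it does not suffice to assume that there is some strongly compact cardinal below \(\kappa\).

Our argument starts from a supercompact cardinal, and we do not know whether a strongly compact cardinal is enough. We have also treated one \(\mu\) at a time. Can clause (2) of Theorem \ref{JumpThm} hold simultaneously for all \(\mu\) of cofinality at least \(\kappa\)?

\end{document}
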